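\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bA}{\mathbf A}
\newcommand{\dC}{\mathbb C}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\dT}{\mathbb T}
\newcommand{\dV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\sS}{\mathscr S}
\newcommand{\rH}{\mathrm H}
\newcommand{\rM}{\mathrm M}
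\newcommand{\sL}{\mathsf L}
\newcommand{\ttt}{\mathtt t}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bZ}{\boldsymbol Z}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\rb}{\mathrm b}
\newcommand{\nb}{\mathrm{nb}}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\fZ}{\mathfrak Z^\natural_{\mathrm{fin}}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title[Motivic special classes and $L$-derivatives]{Heights of motivic special classes and $L$-derivatives in arbitrary rank, weight and ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Y.~Liu has proved a Gross--Zagier formula, in doubling form, for $\mathrm U(1,1)$ in all balanced weights and with arbitrary ramification, and has conjectured its analogue for $\mathrm U(r,r)$. We prove the formula for every $r$, again in all balanced weights and with arbitrary ramification, when the Shimura varieties are proper and the finite components of the representation are generic. Every cuspidal representation of $\GL_{2r}$ of hermitian type and balanced weight has a descent with generic finite components. We deduce that a simple central zero forces the nonvanishing of the corresponding motivic cohomology. No modularity of generating functions is used. The local heights at bad places are controlled by a Thom class on a relative Banach--Colmez space over the Hodge--Tate period domain.
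\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The formula of Gross and Zagier \cite{GZ86} is proved by comparing a height and an $L$-derivative place by place. The places of bad reduction have been the main obstacle to its generalizations. For Shimura curves, Yuan, Zhang and Zhang \cite{YZZ13} found that the local heights at these places need not be computed. They are accounted for by theta series of nearby definite spaces, which a representation of root number $-1$ does not see. Their argument relies on regular models of curves.

Two extensions have been pursued. The first raises the weight. After S.~Zhang's work on Kuga--Sato varieties \cite{Zha97} (see also the recent preprint \cite{Du}), Liu \cite{Liu} proved a formula for unitary groups in two variables, in all balanced weights and with arbitrary ramification. The second raises the rank. Li and Liu \cite{LL21,LL22} and Chi \cite{Chi} proved the arithmetic inner product formula of \cite{Liu11} for $\mathrm U(r,r)$. They assume that the weight is trivial, that the $2$-adic places split, and that the representation is spherical or almost spherical at every nonsplit place. For the trivial weight and arbitrary ramification, Qiu \cite{Qiu} showed that the central derivative is a quotient of periods.

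In this article we extend Liu's formula to every rank, keeping both the weight and the ramification general.

\subsection{Motivic special classes}

We work in the setting of \cite{Liu}. Let $E/F$ be a CM extension such that $E$ contains an imaginary quadratic field $E_0$. Let $r\geq1$, put $n=2r$, and let $G=G_r$ be the quasi-split unitary group in $n$ variables. Let $\lambda$ be a balanced hermitian $E$-weight of rank $n$.

An incoherent totally positive definite hermitian space $V$ over $\bA_E$ of rank $n$, with unitary group $H$, gives Shimura varieties $X_L$ over $E$ of dimension $n-1$. They are proper whenever $F\neq\dQ$. Liu constructs motives $\rM_{L,\lambda}$ over $X_L$ and classes $Z^\lambda_T(\phi)_L(g)$, for $T\in\Herm_r(F)^+$, $\phi\in\sS((V^\infty)^r)^L$ and $g\in G(\bA_F)$. These are vector-valued, with components in $\rH^{2r}(X_L,\rM_{L,\lambda}(r))_\dC$. He defines a height pairing $\langle\;,\;\rangle^\ell_{\lambda,L}$, with values in $\dC\otimes\dQ_\ell$, on the subspace $\rH^{2r}(X_L,\rM_{L,\lambda}(r))^{\langle\ell\rangle}$ of classes that are $\ell$-adically trivial over $E_u$ for all finite $u\nmid\ell$.

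He makes two conjectures. The first \cite[Conjecture~1.1]{Liu} asserts that $\sum_TZ^\lambda_T(\phi)_L$ is a holomorphic automorphic form, so that it defines theta lifts $\Theta^\lambda_\phi(\varphi)$. The second \cite[Conjecture~1.2]{Liu} is the \emph{motivic arithmetic inner product formula}
\begin{equation}\label{eq:conj}
\langle\Theta^\lambda_{\phi_1}(\varphi_1),\Theta^\lambda_{\phi_2}(\varphi_2)\rangle^\ell_\lambda
=\frac{L'(\frac12,\pi)}{b_{2r}(0)}\cdot C(\lambda)\cdot\fZ(\underline\varphi,\phi_1\otimes\ol{\phi_2}).
\end{equation}
Here $b_{2r}(0)$ and $C(\lambda)$ are nonzero constants, and $\fZ$ is the normalized doubling zeta integral. For $r=1$, Liu proves an unconditional form of \eqref{eq:conj}, in which the generating series of the heights takes the place of the theta lifts \cite[Theorems~1.5 and~1.6]{Liu}.

\subsection{Results for unitary groups of even rank}

Let $(\pi,\cA_\pi)$ be a holomorphic tempered cuspidal automorphic representation of $G(\bA_F)$ of weight $\lambda$. Let $V=V(\pi)$ be the space given by theta dichotomy; for any other $V$, both sides of \eqref{eq:conj} vanish. Throughout the article we assume the following.
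\begin{itemize}
\item The space $V$ is incoherent, that is, $\epsilon(\pi)=-1$, and the $X_L$ are proper.
\item For every finite place $v$, $\pi_v$ is generic with respect to some Whittaker datum.
\end{itemize}
The second condition is automatic at split places, at unramified places, and when $r=1$. It does not restrict the $L$-parameters.

Fix a finite set $\Diamond$ of rational primes containing $2$, the primes ramified in $E$, the primes above which $\pi$ is not spherical, and at least two primes nonsplit in $E_0$. Fix a prime $\ell\notin\Diamond$, and let $L^\Diamond$ be the stabilizer of a self-dual lattice $\Lambda^\Diamond$ in $V^{\infty,\Diamond}$.

\begin{theorem}[Proposition \ref{pr:test} and Theorem \ref{th:kernel}]\label{th:main}
There are a level $L=L_\Diamond L^\Diamond$ and functions $\phi_1,\phi_2\in\sS((V^\infty)^r)^L$ with the following properties.
\begin{enumerate}
\item The functional $\fZ(-,\phi_1\otimes\ol{\phi_2})$ is nonzero, and all $Z^\lambda_T(\phi_i)_L(g)$ lie in the domain of the height pairing.
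\item For $g_1,g_2\in G(\bA_F^\Diamond)$, the series
\[
\vol^\natural(L)\sum_{T_1,T_2\in\Herm_r(F)^+}
\langle Z^\lambda_{T_1}(\phi_1)_L(g_1),Z^\lambda_{T_2}(\phi_2)_L(g_2)\rangle^\ell_{\lambda,L}
\]
has complex coefficients and converges absolutely. It is the restriction of a unique element $\mathfrak I$ of $\cA_{\lambda^+}(G)^{\mathrm{hol}}\otimes\ol{\cA_{\lambda^+}(G)^{\mathrm{hol}}}$.
\item For every pair $\underline\varphi=(\varphi_1,\varphi_2)$ of holomorphic forms of weight $\lambda$ in $\pi$,
\[
\iint_{(G(F)\backslash G(\bA_F))^2}\mathfrak I(g_1,g_2)\,\ol{\varphi_1(g_1)}\varphi_2(g_2)\rd g_1\rd g_2
=\frac{L'(\frac12,\pi)}{b_{2r}(0)}\cdot C(\lambda)\cdot\fZ(\underline\varphi,\phi_1\otimes\ol{\phi_2}).
\]
\end{enumerate}
\end{theorem}

The first corollary is a height formula for actual motivic classes. It gives the nonvanishing predicted by the Beilinson--Bloch conjecture \cite[Conjecture~1.9]{Liu}.

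\begin{corollary}\label{co:bb}
For every $\underline\varphi$ there are finite linear combinations $c_1,c_2$ of motivic special classes such that $\vol^\natural(L)\langle c_1,c_2\rangle^\ell_{\lambda,L}$ is the right-hand side of Theorem \ref{th:main}(3). If $L'(\frac12,\pi)\neq0$, then the localization of $\rH^{2r}(X_L,\rM_{L,\lambda}(r))^{\langle\ell\rangle}_\dC$ at the Satake character of $\pi^{\infty,\Diamond}$ is nonzero.
\end{corollary}

\begin{corollary}\label{co:aipf}
Suppose that the motivic generating function of $V$ in weight $\lambda$ is modular. Then \eqref{eq:conj} holds for all $\underline\varphi$ and all Schwartz functions $\phi_1,\phi_2$ fixed by $L_\ell$. For $\lambda=\mathbf 0$ the hypothesis is a theorem of Raum \cite{Rau}.
\end{corollary}

\begin{corollary}\label{co:gl}
Suppose that $F\neq\dQ$. Let $\Pi$ be any conjugate self-dual cuspidal representation of $\GL_{2r}(\bA_E)$, cohomological of balanced weight $\lambda$ and of root number $-1$. Then $\Pi$ is the base change of some $\pi$ to which the above results apply.
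\end{corollary}

By \cite{NT}, this covers the base change to $E$ of any odd symmetric power of a non-CM Hilbert newform of trivial character, of any level and any weights $\geq2$, when the root number is $-1$.

\begin{remark}
We do not prove the modularity conjecture for $\lambda\neq\mathbf 0$. We do not treat non-proper $X_L$, or members of an $L$-packet that are nongeneric at a finite place. Genericity is used only in Proposition \ref{pr:test}.
\end{remark}

\subsection{Structure of the article}

In Chapter \ref{ss:2} we construct the test functions. At a bad place, one of them is \emph{null}: its Radon transforms along isotropic lines vanish.

In Chapter \ref{ss:3} we show that a Hecke operator then kills the local heights at the bad places. The class of a special cycle is induced by a purely local class on a Banach--Colmez space. Over the nonbasic locus, this local class is the Radon transform of the test function. Over the basic locus, the induction factors through theta series of a nearby definite space, as in \cite{YZZ13}. The construction is guided by the description of the Hodge--Tate period map in \cite{CS17,Zha,DvHKZ}.

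In Chapter \ref{ss:4} we deduce the archimedean comparison in weight $\lambda$ from the one in trivial weight. For $r=1$ the comparison is due to Liu \cite{Liu26}. We use the forms of Kudla--Millson \cite{KM90} and Funke--Millson \cite{FM06}, and a transgression like that of Garcia--Sankaran \cite{GS19}. The device of correcting the Eisenstein series by a pairing of two theta series appears, for the trivial weight, in \cite{Qiu}.

In Chapter \ref{ss:5} we prove the main results.

\subsection{Notation and conventions}

Unexplained notation is that of \cite{Liu}.
\begin{itemize}
\item $T(x)$ is the moment matrix of a tuple $x$. A function of $n$-tuples is \emph{regularly supported} if $T(x)$ is nonsingular on its support. We write $\omega$ for all Weil representations, and $P_r$ for the Siegel parabolic of $G$.
\item For a nonsplit place $v$, $V(v)$ is the hermitian space over $E$ that agrees with $V$ away from $v$, of signature $(n-1,1)$ at $v$ if $v$ is real. These spaces are anisotropic.
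\item $\mu^\lambda(x)$ is the equivariant polynomial of \cite[Construction~2.8]{Liu}, obtained by projecting tensor powers of $x$ to harmonic tensors. The refined class $\bZ^\lambda_T(\phi)_L$ is the sum of the special cycles $Z(x)_L$ with coefficients $\phi(x)\mu^\lambda(x)$. Contractions of vector-valued forms are left implicit.
\item We take $L=L^\Diamond\prod_{v\mid\Diamond}L_v$, where $L_v$ is a sufficiently small pro-$p$ group for $v\mid p$.
\end{itemize}
We use the endoscopic classification \cite{Mok15}. We also use \cite[Lemma~4.9]{Liu}, which is already needed to formulate \eqref{eq:conj}. Its proof rests on the description of the cohomology of $X_L$ recalled in \cite[Hypothesis~6.6]{LL21}.

\section{Preliminaries on representation theory}\label{ss:2}

\subsection{Theta lifts and Hecke operators}

Let $v$ be a finite place. We recall from \cite[Proposition~3.6]{LL21} and \cite{Yam14} that the maximal $\pi_v$-isotypic quotient of the Weil representation has the form
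\[
\Theta\colon\sS(V_v^r)\to\pi_v\otimes\sigma_v,
\]
with $\sigma_v$ irreducible. Write $\Theta(\phi,\varphi)\in\sigma_v$ for the contraction of $\Theta(\phi)$ with $\varphi\in\pi_v$. Up to a nonzero constant, the local factor of $\fZ$ is the absolutely convergent integral
\begin{equation}\label{eq:zeta}
\int_{G(F_v)}(\omega(g)\phi_1,\phi_2)\,\ol{(\pi_v(g)\varphi_1,\varphi_2)}\rd g
=\bigl(\Theta(\phi_1,\varphi_1),\Theta(\phi_2,\varphi_2)\bigr),
\end{equation}
where the right-hand side is a nondegenerate invariant form on $\sigma_v$.

Let $\chi$ be the character of the spherical Hecke algebra on $(\sigma^{\infty,\Diamond})^{L^\Diamond}$; this is the Satake character of $\pi$. Let $\dT$ be the spherical Hecke algebra, with coefficients in $\ol\dQ\subseteq\dC$, at the primes outside $\Diamond\cup\{\ell\}$ that split in $E_0$. The places of $E$ above these primes have density one. By Chebotarev's theorem for the associated Galois representations, the base change of a cohomological discrete automorphic representation of a unitary group in $n$ variables is determined by its character on $\dT$.

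\begin{lemma}\label{le:theta}
Let $v$ be a nonsplit place of $F$.
\begin{enumerate}
\item The global theta lift of $\pi$ to $\mathrm U(V(v))$ is zero.
\item Suppose that $v\mid\Diamond$. For $L^\Diamond$-invariant $\phi$, the function $h\mapsto\sum_{x\in V(v)^r}\omega(g,h)\phi(x)$ is orthogonal to all automorphic forms on which $\dT$ acts by $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the Rallis inner product formula \cite{Yam14}, since $\pi$ is tempered and $L(\frac12,\pi)=0$.

If (2) fails, then the conjugate of some automorphic representation $\sigma'$ with character $\chi$ has a nonzero theta lift to $G_r$. Its lifts to $G_{r'}$ with $r'<r$ vanish, for otherwise $\sigma'$ would be nontempered at the split places. So the lift is cuspidal. An irreducible summand $\pi'$ of it has the same base change as $\pi$. By \cite{Mok15}, $\pi'$ is tempered and $L(\frac12,\pi')=0$. Its lift to $\mathrm U(V(v))$ therefore vanishes as in (1), which is a contradiction.
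\end{proof}

\begin{lemma}\label{le:trivial}
There is $\ttt_0\in\dT$ with $\chi(\ttt_0)\neq0$ that annihilates $\rH^{2r}(X_{L,E_u},V_{\ell,L,\lambda}(r))$ for all finite $u\nmid\ell$. If moreover $u\nmid\Diamond$, it annihilates the same cohomology group of the smooth model over $O_{E_u}$.
\end{lemma}

\begin{proof}
By \cite[Lemma~4.9]{Liu}, an operator with the first property exists in the full spherical algebra away from $\Diamond\cup\{\ell\}$. The geometric cohomology of $X_L$ is a finite-dimensional semisimple Hecke module. Its $\chi$-eigenspaces for $\dT$ and for the full algebra coincide. By the Hochschild--Serre spectral sequence, we may take for $\ttt_0$ the cube of an element of $\dT$ that projects onto this eigenspace. Finally, the cohomology of a smooth proper model injects into that of its generic fiber.
\end{proof}

\subsection{Null Schwartz functions}

Let $w$ be a finite place of $E$ above $v$, and let $V_w\subseteq V_v$ be the corresponding factor. For an isotropic $E_w$-line $W\subseteq V_w$, put
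\[
\Rad_W\phi(x)=\int_{W^r}\phi(x+z)\rd z,\qquad x\in(W^\perp/W)^r.
\]
If $v$ splits, every line in $V_w$ is isotropic.

\begin{definition}\label{de:adm}
A function $\phi\in\sS(V_v^r)$ is \emph{$w$-null} if $\Rad_W\phi=0$ for all such $W$. A pair $(\phi_1,\phi_2)$ of $\ol\dQ$-valued functions in $\sS(V_v^r)$ is \emph{admissible} in the following cases.
\begin{enumerate}
\item The place $v$ splits as $w\ol w$, $\phi_1$ is $w$-null, and $\phi_2$ is $\ol w$-null.
\item The place $v$ is nonsplit, $\phi_1$ is null, and for every $x\in\supp(\phi_1\otimes\phi_2)$ all matrices in $T(x)+\Herm_n(O_{F_v})^\vee$ are nonsingular and represented by $V_v$. The dual lattice is taken for $\psi_{F,v}\circ\tr$.
\end{enumerate}
\end{definition}

By Fubini's theorem, the analogous integrals of a $w$-null function vanish for every nonzero totally isotropic subspace of $V_w$.

\begin{proposition}\label{pr:test}
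For every finite $v$, there is an admissible pair for which \eqref{eq:zeta} is not identically zero in $(\varphi_1,\varphi_2)$.
\end{proposition}

We need two lemmas for nonsplit $v$. We drop $v$ from the notation until the end of this chapter. Let $N_G\subseteq P_r$ be the standard maximal unipotent subgroup, and $\psi_G$ a character for which $\pi$ is generic. Then $\psi_G(n(b))=\psi_F(\tr T_0b)$, where $T_0=\mathrm{diag}(0,\dots,0,t)$ and $t\neq0$. For a compact open subgroup $N'\subseteq N_G$, let $e_{N'}$ be the projector onto the $\psi_G$-eigenspace of $N'$.

\begin{lemma}\label{le:whittaker}
An $(N_G,\psi_G)$-equivariant distribution on $V^r$ is supported on $V^r_{T_0}$. It is determined by its restriction to the set $\Omega$ of linearly independent tuples in $V^r_{T_0}$. For every $\phi$, the function $e_{N'}\phi$ is null when $N'$ is large.
\end{lemma}

\begin{proof}
The first assertion follows from the action of the $n(b)$. If $x\in V^r_{T_0}$ is dependent, then $x_j=\sum_{i<j}c_ix_i$ for some $j<r$. The operations
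\[
x_{j+1}\mapsto x_{j+1}+a\Bigl(x_j-\sum_{i<j}c_ix_i\Bigr),\qquad a\in E,
\]
fix $x$, and $\psi_G$ is nontrivial on them. So the dependent tuples support no equivariant distribution \cite[\S6]{BZ76}.

The same argument applies to $W^\perp/W$. This space has dimension $2r-2$, so $r-1$ independent vectors spanning an isotropic subspace are orthogonal to no anisotropic vector. Hence $\sS((W^\perp/W)^r)$ has no $(N_G,\psi_G)$-coinvariants, and each of its vectors is killed by $e_{N'}$ for large $N'$. The map $\Rad_W$ is $G$-equivariant. An open subgroup of $H$ fixing $\phi$ has finitely many orbits on isotropic lines. So one $N'$ works for all $W$.
\end{proof}

By Witt's theorem, $\Omega$ is a single $H$-orbit. Fix $x^0=(e_1,\dots,e_{r-1},e)\in\Omega$, and let $\Omega'$ be the set of $x\in V^r$ such that $(x^0,x)$ is a basis of $V$.

\begin{lemma}\label{le:span}
The span of the $G$-translates of $\sS(\Omega')$ contains every null function.
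\end{lemma}

\begin{proof}
Write $V=(I\oplus I^*)\perp Ee\perp Ee'$, where $I=\langle e_1,\dots,e_{r-1}\rangle$. Let $W_r$ be the skew-hermitian space of $G$, and $Y$ the Lagrangian stabilized by $P_r$, so that $V^r=V\otimes W_r/Y$. The partial Fourier transform along $I$ gives the mixed model. It consists of Schwartz functions of
\[
(\mathbf w,y,y')\in W_r^{r-1}\times W_r/Y\times W_r/Y,
\]
and $G$ acts linearly on the variable $\mathbf w$. In this model, $\sS(\Omega')$ consists of the functions supported where $(\mathbf w,y')$ gives a basis of $W_r/Y$. For a line $W\subseteq I$, the map $\Rad_W$ is the restriction to the tuples $\mathbf w$ satisfying the corresponding linear relation. So null functions vanish at all dependent $\mathbf w$.

The span $\Sigma$ in the statement is stable under multiplication by locally constant functions of $\mathbf w$. It therefore suffices to show that $\sS(V^r)/\Sigma$ has zero fiber at each independent $\mathbf w$.

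The Heisenberg group of $W_r$ acts on the variable $y'$ by a Schr\"odinger representation $\rho$, compatibly with $G$. Suppose that $Y\cap\langle\mathbf w\rangle=0$, so that $\mathfrak l=Y\cap\mathbf w^\perp$ is a line. The fiber of $\sS(\Omega')$ at $\mathbf w$ consists of the functions vanishing where $y'\perp\mathfrak l$. This is the span of the images of $\rho(\eta)-1$ for $\eta\in\mathfrak l$. By equivariance, the fiber of $\Sigma$ contains these images for the line $Y'\cap\mathbf w^\perp$, for every Lagrangian $Y'$ with $Y'\cap\langle\mathbf w\rangle=0$.

Such $Y'$ exist, because Lagrangians are Zariski dense in the Grassmannian. Take one, with line $\mathfrak l$. As $\mathfrak l\not\subseteq\langle\mathbf w\rangle$, there is an isotropic line $\mathfrak l'\subseteq\mathbf w^\perp$ not orthogonal to $\mathfrak l$. Then $\mathfrak l'\not\subseteq\langle\mathbf w\rangle$. The same density argument in $\mathfrak l'^\perp/\mathfrak l'$ extends $\mathfrak l'$ to a Lagrangian meeting $\langle\mathbf w\rangle$ trivially. So the fiber of $\sS(V^r)/\Sigma$ is a quotient of the coinvariants under the group generated by $\mathfrak l$ and $\mathfrak l'$. This group contains the center of the Heisenberg group, which acts by a nontrivial character. Hence the fiber is zero.
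\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:test}]
Suppose first that $v=w\ol w$ splits. The partial Fourier transform along $V_w$ identifies $\sS(V^r)$ with $\sS(V_{\ol w}^n)=\sS(\mathrm{Mat}_n(F_v))$. The functions supported on $\GL_n(F_v)$ are $w$-null, since $\Rad_W$ only involves $n$-tuples lying in a hyperplane. They form the regular representation of $G\simeq\GL_n(F_v)$, on which \eqref{eq:zeta} is nonzero. So the $w$-null functions surject onto the irreducible representation $\pi\otimes\sigma$. The same holds for $\ol w$. Both spaces of null functions are defined over $\dQ$, and the assertion follows.

Now let $v$ be nonsplit. Composing $\Theta$ with the Whittaker functional gives a nonzero $H$-equivariant map $\Theta_\psi\colon\sS(V^r)\to\sigma$ with $\Theta_\psi e_{N'}=\Theta_\psi$. By Lemma \ref{le:whittaker}, $\Theta$ is nonzero on null functions, hence maps them onto $\pi\otimes\sigma$. By Lemma \ref{le:span}, the vectors $\Theta(\phi_2,\varphi_2)$ with $\phi_2\in\sS(\Omega')$ span $\sigma$.

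By Lemma \ref{le:whittaker} and Frobenius reciprocity, there is a nonzero functional $l$ on $\sigma$ such that
\[
(\Theta_\psi\phi,\xi)=\int_{H/H_{x^0}}\phi(hx^0)\,\ol{l(h^{-1}\xi)}\rd h,\qquad\xi\in\sigma,
\]
for all $\phi$ supported on independent tuples. Choose a characteristic function $\phi_2\in\sS(\Omega')$ and a vector $\varphi_2$ such that $\xi=\Theta(\phi_2,\varphi_2)$ satisfies $l(\xi)\neq0$. Let $\phi$ be the characteristic function of a small neighborhood of $x^0$. Then $(\Theta_\psi\phi,\xi)\neq0$, and $\phi\otimes\phi_2$ is regularly supported.

Put $\phi_1=e_{N'}\phi$ with $N'$ large. It is null, and $(\Theta_\psi\phi_1,\xi)\neq0$. The function $\phi_1\otimes\phi_2$ is still regularly supported, because $P_r$ preserves the span of a tuple. Finally, translate both functions by $m(a)$ for a sufficiently small scalar $a$. This dilates the compact set $T(\supp(\phi_1\otimes\phi_2))$ inside the open cone of nonsingular matrices represented by $V$, and makes the pair admissible.
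\end{proof}

\section{Local heights at bad places}\label{ss:3}

Fix $p\in\Diamond$, places $u\mid v\mid p$ of $E$ and $F$, and an admissible pair $(\phi_{1,v},\phi_{2,v})$ fixed by $L_v$.

\begin{theorem}\label{th:bad}
There is $\ttt_u\in\dT$ with $\chi(\ttt_u)\neq0$ having the following property. Let $\phi_i=\phi_{i,v}\otimes\phi_i^v$ be $L$-invariant, with $\phi_1\otimes\phi_2$ regularly supported at some nonsplit place above $\Diamond$. Let $T_1,T_2$ be totally positive definite. If $\bZ^\lambda_{T_1}(\ttt_u\phi_1)_L$ and $\bZ^\lambda_{T_2}(\phi_2)_L$ lie in the domain of the height pairing, then their local height at $u$ is zero.
\end{theorem}

\subsection{The Hodge--Tate period map}

Choose a large finite extension $K$ of $\breve E_u$ and a $K$-point of the auxiliary moduli scheme of \cite[\S3.1]{Liu}, with elliptic curve $A_0$ of good reduction. Then $X=X_{L,K}$ carries a universal abelian scheme $A$. Since the Shimura datum is anisotropic modulo center, $A$ extends to an abelian scheme over a projective model $\mathfrak X$ of $X$, obtained by normalizing a Siegel moduli scheme \cite{MP19}. Nothing is needed about the singularities of $\mathfrak X$.

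Let $\cX=\varprojlim_{L'_v}X_{L'_vL^v,K}$, regarded as a diamond. We use the formalism of \cite{Sch}. All cohomology is absolute, and $\rH_c$ refers to supports proper over $K$.

For an affinoid perfectoid $\mathrm{Spa}(R,R^+)$ over $\cX$, the $p$-divisible groups of $A_0$ and $A$ over $R^+/p$ define vector bundles $\cE(A_0)$ and $\cE(A)$ on the Fargues--Fontaine curve. The bundle $\cE(A)$ contains $V_pA\otimes\cO$, with quotient $\mathrm{Lie}\,A$ at the untilt \cite[\S5.1]{SW13}. Decompose $\mathcal Hom_{E_0}(\cE(A_0),\cE(A))$ according to the places $v'\mid p$. The trace of $e\in E$ on $\mathrm{Lie}\,A$ is $n\Tr_{E/E_0}(e)-e+\ol e$. This has two consequences.
\begin{itemize}
\item For $v'\neq v$, no modification takes place. So an $E_0$-linear quasi-homomorphism $\nu\colon A_0\to A$ modulo $p$ has \'etale realizations $\nu^v$ at all finite places other than $v$.
\item The $v$-component $\cE$ is obtained from $V_v\otimes\cO$ by allowing a simple pole along a line $y\subseteq V_w\otimes_{E_w}R$, and by imposing the condition of lying in $y^\perp$ at the conjugate embedding. Here $w$ is the place above $v$ given by the conjugate of $E\to K$.
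\end{itemize}
Thus $\cE$ is pulled back along the Hodge--Tate period map
\[
\pi_{\mathrm{HT}}\colon\cX\to\Fl=\mathbb P(V_w\otimes_{E_w}K),
\]
which records $y$. Let $\cB\to\Fl$ be the relative Banach--Colmez space of sections of $\cE$. It is a locally spatial diamond, partially proper over $\Fl$ \cite[Proposition~II.2.16]{FS}, with an $E_v$-valued hermitian form. Taking the polar part defines a map $\res$ from $\cB$ to a line bundle on the $v$-site of $\Fl$. Its kernel is $\{(y,x)\in\Fl\times V_v: x\perp y\}$.

For a geometric point $y$, let $W_y\subseteq V_w$ be the smallest $E_w$-subspace whose scalar extension contains $y$. Let $\Fl^\nb$ be the locus where $W_y$ is totally isotropic. It is closed, since the totally isotropic subspaces form a compact set. Let $\Fl^\rb$ be its complement, which is empty if $v$ splits.

\begin{lemma}\label{le:fiber}
If $y\in\Fl^\rb$, then $\cE_y$ is semistable of slope zero. If $y\in\Fl^\nb$ and $W=W_y$, then $\cB_y$ is an extension of $W^\perp/W$ by a group $\mathbb D$ whose underlying space is a perfectoid open disc. In that case the hermitian form factors through $W^\perp/W$, the kernel of $\res$ is $W^\perp$, and $W^\perp\cap\mathbb D=W$.
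\end{lemma}

\begin{proof}
Work on the curve for $E_w$, and put $W=W_y$ and $k=\dim W$. Allowing the pole in $W\otimes\cO$ gives a bundle of degree one with nonnegative slopes. It has no nonzero map to $\cO$, by the minimality of $W$. So it is $\cO(1/k)$. Allowing the pole in $V_w\otimes\cO$ thus gives $\cO(1/k)\oplus\cO^{n-k}$.

A subsheaf of this bundle has a positive slope exactly when it contains $\cO(1/k)$. The bundle $\cE_y$ has degree zero, and it contains $\cO(1/k)$ exactly when $W\perp y$. By minimality, this means $W\subseteq W^\perp$. This proves the first assertion.

In the second case, $\cB_y$ is the sum of $\mathbb D=\rH^0(\cO(1/k))$ and the constant sections orthogonal to $y$, that is, $W^\perp$. The form is trivial on $\mathbb D$ for slope reasons. The space $\mathbb D$ is a disc by \cite[Proposition~II.2.5]{FS}.
\end{proof}

\subsection{A local special class}

Fix a totally positive definite $T\in\Herm_r(F)$ and an $L$-invariant function $\phi=\phi_v\otimes\phi^v$ with values in the ring of integers $O$ of a large number field. Put $O_N=O/\ell^N$. Let $\dV$ be a lattice over $O\otimes\dZ_\ell$ in the scalar extension of $V_{\ell,L,\lambda}$, and put $\dV_N=\dV/\ell^N$. We take $\dV$ large enough to contain the components of $\mu^\lambda(x_\ell)$ for $x\in\supp\phi$. Consider
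\[
g\colon\cQ=\{s\in\cB^r:T(s)=T\}\to\Fl.
\]
For $U\subseteq\Fl$, a subscript $U$ denotes the preimage of $U$. We put $U^\rb=U\cap\Fl^\rb$ and $U^\nb=U\cap\Fl^\nb$.

The common zero locus of $\res(s_1),\dots,\res(s_r)$ is
\[
\mathcal Z=\{(y,x)\in\Fl\times(V_v^r)_T:x\perp y\}\subseteq\cQ.
\]
By the Kummer sequence, each $\res(s_i)$ has a first Chern class supported on its zero locus. Their product lies in $\rH^{2r}_{\mathcal Z}(\cQ,O_N(r))$. Multiply it by the locally constant function $\phi_v(x)$ on $\mathcal Z$. The result has proper support, lying over the compact set
\[
\mathcal W(\phi_v)=\bigcup_{x\in\supp\phi_v}\{y:y\perp x\}.
\]
For a partially proper open $U\supseteq\mathcal W(\phi_v)$, we obtain a class $c(\phi_v)\in\rH^{2r}_c(\cQ_U,O_N(r))$.

\begin{proposition}\label{pr:local}
If $\phi_v$ is $w$-null, then $c(\phi_v)$ comes from $\rH^{2r}_c(\cQ_{U^\rb},O_N(r))$.
\end{proposition}

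\begin{proof}
We must show that the restriction to $\cQ_{U^\nb}$ vanishes. By Lemma \ref{le:fiber}, the fiber of $g$ at $y\in\Fl^\nb$ is $\mathbb D^r\times(W^\perp/W)^r_T$, with $W=W_y$. The compactly supported cohomology of $\mathbb D^r$ is $O_N(-r)$ in degree $2r$. So $Rg_!O_N(r)$ is concentrated in degree $2r$ on $U^\nb$, and
\[
\rH^{2r}_c(\cQ_{U^\nb},O_N(r))=\rH^0_c(U^\nb,R^{2r}g_!O_N(r)).
\]
Vanishing can therefore be checked on stalks.

The stalk of $c(\phi_v)$ at $y$ is a function on $(W^\perp/W)^r_T$. Its value at $x$ is the image of $\phi_v(x+\cdot)$ under the linear map
\[
\sS(W^r,O_N)\to\rH^{2r}_c(\mathbb D^r,O_N(r))=O_N
\]
given by the localized Chern class. This map is equivariant for translation by $W^r$, since $\res$ is invariant. The divisible group $W^r$ acts trivially on the finite target. So the map is a multiple of the Haar integral, which exists because $p$ is invertible in $O_N$. It kills $\phi_v(x+\cdot)$, since $\phi_v$ is null.
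\end{proof}

\subsection{From the local class to special cycles}

Let $\widetilde X\to X$ be the sheaf classifying $r$-tuples $\nu$ of $E_0$-linear quasi-homomorphisms $A_0\to A$ over $R^+/p$ with $T(\nu)=T$ and $\nu^v\in\supp\phi^v$. Let $\widetilde\cX$ be its pullback to $\cX$. Taking the realization at $v$ gives a correspondence over $\Fl$:
\[
\cQ\xleftarrow{\ a\ }\widetilde\cX\xrightarrow{\ b\ }\cX.
\]

\begin{lemma}\label{le:proper}
The map $b$ is \'etale and partially proper, and $a$ is proper.
\end{lemma}

\begin{proof}
The denominators of $\nu$ away from $p$ divide a fixed integer $M$. Let $\widetilde X_i$ be the locus where $Mp^i\nu$ is integral over $R^+/p$. The scheme of tuples of homomorphisms with a given moment matrix is finite and unramified over $\mathfrak X$. \'Etale locally on $\mathfrak X$, it is a disjoint union of closed subschemes $\{f_1=\dots=f_k=0\}$. There $\widetilde X_i$ is open and closed in the disjoint union of the rational domains $\{|f_1|,\dots,|f_k|\leq|p|\}$. So $\widetilde X_i$ is quasi-compact, separated and \'etale over $X$, and $\widetilde X$ is the increasing union of these open subspaces.

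Consider a $(C,C^+)$-point of $X$. A homomorphism over $O_C/p$ extends uniquely to $C^+/pO_C$, by the finiteness just used. After multiplication by $p$, it lifts along the square-zero extension $C^+/p\to C^+/pO_C$. Hence $b$ is partially proper, and the closure of $\widetilde X_i$ lies in $\widetilde X_{i+1}$.

It remains to see that $a$ is quasi-compact. Let $\cQ'\subseteq\cQ$ be a quasi-compact open subset, and cover $\cX\times_\Fl\cQ'$ by an affinoid perfectoid $\mathrm{Spa}(R,R^+)$. The functor $\cE$ is fully faithful on $p$-divisible groups over $R^\circ/p$ up to isogeny, by \cite[Theorem~A]{SW13} and \cite[\S2]{PR24}. So the tautological sections are quasi-homomorphisms of $p$-divisible groups over $R^\circ/p$, and one power of $p$ makes them integral. The denominators at the other places above $p$ are bounded by the support of $\phi^v$. Thus all rank-one points of $a^{-1}(\cQ')$ lie over one $\widetilde X_i$, and $a^{-1}(\cQ')$ lies over $\widetilde X_{i+1}$. Since $\cQ$ is quasi-separated, the lemma follows.
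\end{proof}

Each component of $\phi^v(\nu^v)\mu^\lambda(\nu_\ell)$ is a section $\mathbf s$ of $b^*\dV$. Fix one component. By Lemma \ref{le:proper} we get a map of complexes on $\Fl$,
\[
\tau=b_!(\mathbf s\cup a^*(-))\colon Rg_!O_N\to R\pi_{\mathrm{HT}*}\dV_N.
\]

\begin{lemma}\label{le:cycle}
The class $\tau(c(\phi_v))\in\rH^{2r}_c(\cX_U,\dV_N(r))$ is the cycle class of the corresponding component of $\bZ^\lambda_T(\phi)_L$.
\end{lemma}

\begin{proof}
At a geometric point, $\res(\nu)=0$ exactly when $\nu$ comes from a map of rational Tate modules respecting the Hodge--Tate filtrations. By \cite[Theorem~B]{SW13} and the Serre--Tate theorem, this means that $\nu$ lifts to characteristic zero. So the zero locus of $\res(\nu)$ in $\widetilde X$ is the disjoint union of the $Z(x)_L$, for $x\in L\backslash(V^\infty)^r_T$ with $x^v\in\supp\phi^v$.

The section $\res(\nu)$ is the image of the horizontal de Rham realization of $\nu$ in the last graded piece of the Hodge filtration. Since the Kodaira--Spencer map is an isomorphism and $T$ is nonsingular, it vanishes transversally. Its localized Chern class is thus the cycle class of its zero locus. On $Z(x)_L$ we have $\mathbf s\cdot a^*\phi_v=\phi(x)\mu^\lambda(x)$.
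\end{proof}

Suppose now that $v$ is nonsplit. Put $V^\star=V(v)$, $H^\star=\mathrm U(V^\star)$, $J=H^\star(F_v)$, and
\[
S^\star=H^\star(F)\backslash H^\star(\bA_F^\infty)/L^v.
\]
Over $\Fl^\rb$, the space $\cB$ is a local system of hermitian spaces isomorphic to $V^\star_v$. Let $\cM\to\Fl^\rb$ be the $J$-torsor of its trivializations. A smooth $J$-module $M$ over $O_N$ defines a sheaf $\underline M$ on $\Fl^\rb$.

Let $\cA$ be the module of $J$-smooth sections of the local system on $S^\star$ attached to the lattice $\dV$. It is a lattice in the $\ell$-adic scalar extension of the space of algebraic automorphic forms on $H^\star$ of weight $\lambda$ and level $L^v$.

\begin{lemma}\label{le:basic}
On $\Fl^\rb$ we have $Rg_!O_N=\underline{\sS((V_v^\star)^r_T,O_N)}$ and $R\pi_{\mathrm{HT}*}\dV_N=\underline{\cA/\ell^N}$. The map $\tau$ is induced by
\[
\vartheta_{\phi^v}\colon\sS((V_v^\star)^r_T,O)\to\cA,\qquad
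\vartheta_{\phi^v}(\phi^\star)(h)=\sum_{x\in(V^\star)^r_T}(\phi^\star\otimes\phi^v)(h^{-1}x)\,\mu^\lambda(x).
\]
\end{lemma}

\begin{proof}
This is the basic uniformization \cite[Theorem~6.30]{RZ96} on generic fibers. We recall the argument, which makes no assumption on $p$.

The curve $A_0$ is supersingular, since $p$ is nonsplit in $E_0$. By Lemma \ref{le:fiber}, a rank-one point lies over $\Fl^\rb$ exactly when $A$ has supersingular reduction. At such a point, $A$ is isogenous modulo $p$ to a constant abelian variety \cite[Theorem~5.1.4]{SW13}. So the quasi-homomorphisms modulo $p$ form a totally positive definite hermitian space of rank $n$. It agrees with $V$ away from $v$, hence is $V^\star$. By the \'etaleness in Lemma \ref{le:proper}, these spaces form a local system.

Comparing its realizations with the level structure away from $v$, and with the trivialization of $\cB$ at $v$, gives a $J$-equivariant map $\cX\times_\Fl\cM\to\cM\times S^\star$. It is bijective on geometric points by \cite[Theorem~B]{SW13} and the Serre--Tate theorem. Both sides are proper over $\cM$, so it is an isomorphism. Above $h\in S^\star$, the points of $\widetilde\cX$ are tuples $x\in(V^\star)^r_T$, with realizations $h^{-1}x$. The assertions follow.
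\end{proof}

\subsection{Proof of Theorem \ref{th:bad}}

By linearity we may assume that all functions are $O$-valued, and treat one component at a time. Let $c_1,c_2$ be the two refined cycle classes, with disjoint supports $Z_1,Z_2$. The local height of \cite[\S4.2]{Liu} can be computed over $K$, up to a nonzero factor. There it is the trace of $c_1\cup\ol{\gamma_2}$, where $\gamma_2\in\rH^{2r-1}(X\setminus Z_2,V_{\ell,L,\lambda}(r))$ has boundary $c_2$. So it vanishes if $c_1$ maps to zero in $\rH^{2r}_c(X\setminus Z_2,\dV_N(r))$ for every $N$. By the comparison theorem \cite{Hub96}, and since $L_v$ is pro-$p$, it suffices to prove
\begin{equation}\label{eq:goal}
c_1=0\quad\text{in }\rH^{2r}_c(\cX\setminus Z_2,\dV_N(r))\quad\text{for every }N.
\end{equation}

\emph{Suppose that $v$ splits.} Take $\ttt_u=1$. Exchanging the two cycles if necessary, we may assume that $\phi_{1,v}$ is $w$-null. Apply the above constructions to $(T_1,\phi_1)$ with $U=\Fl$. As $\Fl^\rb$ is empty, Proposition \ref{pr:local} gives $c(\phi_{1,v})=0$.

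The image of $b$ does not meet $Z_2$. Indeed, a common point would carry $n$ quasi-homomorphisms modulo $p$. Their moment matrix is nonsingular by the regular support condition, and singular by Lemma \ref{le:fiber}. So $\tau$ factors through $\rH^{2r}_c(\cX\setminus Z_2,\dV_N(r))$, and Lemma \ref{le:cycle} gives \eqref{eq:goal}.

\emph{Suppose that $v$ is nonsplit.} The compact sets $\mathcal W(\phi_{1,v})$ and $\mathcal W(\phi_{2,v})$ are disjoint, since no line is orthogonal to a basis. Choose a quasi-compact open $U'\supseteq\mathcal W(\phi_{2,v})$ whose closure misses $\mathcal W(\phi_{1,v})$. It has finitely many $L_v$-translates, so we may assume that it is $L_v$-stable. Let $U$ be the complement of its closure. Then $\cX_U$ does not meet $Z_2$, whatever $T_2$ and $\phi_2^v$ are.

The quotient $\cX_{U^\rb}/L_v$ is the complement in $X$ of the closure of a quasi-compact open subset. That subset is the union of the image of $\cX_{U'}$ and the tube of the nonsupersingular locus of $\mathfrak X$. By \cite[Proposition~6.1.1]{Hub96} and the finiteness of the Galois cohomology of $K$, the group
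\begin{equation}\label{eq:finite}
\rH^*_c(\cX_{U^\rb}/L_v,\dV_1(r))=\rH^*_c(U^\rb,\underline{\cA/\ell}(r))^{L_v}
\end{equation}
is finite.

Every smooth $\dZ[1/p][J]$-module is functorially the direct sum of its components of given depth. The component of a given depth is generated by its vectors fixed under an open subgroup depending only on the depth \cite[Appendix]{Dat09}. Compactly supported cohomology commutes with direct sums, so only finitely many depths contribute to \eqref{eq:finite}. We thus get a $\dT$-stable decomposition $\cA=\cA'\oplus\cA''$, in which $\cA'$ is generated by its vectors fixed under one open subgroup of $J$, and
\begin{equation}\label{eq:deep}
\rH^*_c(U^\rb,\underline{\cA''/\ell^N}(r))^{L_v}=0.
\end{equation}
This holds for $N=1$ by construction, and for all $N$ by d\'evissage.

The algebra $\dT$ acts semisimply on $\cA'[1/\ell]$, through finitely many characters. Choose an integral $\ttt_u\in\dT$ with $\chi(\ttt_u)\neq0$ that is killed by all of these characters other than $\chi$. It does not depend on $N$, $T_i$ or $\phi_i^v$. Each $\vartheta_{\phi_1^v}(\phi^\star)$ is a Fourier coefficient of a theta function, so it has no $\chi$-component by Lemma \ref{le:theta}(2). Hence $\vartheta_{\ttt_u\phi_1^v}=\ttt_u\vartheta_{\phi_1^v}$ takes values in $\cA''$.

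Apply the constructions to $(T_1,\ttt_u\phi_1)$. By Proposition \ref{pr:local} and Lemmas \ref{le:cycle} and \ref{le:basic}, the class $c_1\in\rH_c^{2r}(\cX_U,\dV_N(r))$ comes from $\rH^{2r}_c(U^\rb,\underline{\cA''/\ell^N}(r))$. It is $L_v$-invariant. Averaging over $L_v$ and using \eqref{eq:deep}, we find that it is zero. This proves \eqref{eq:goal}. \qed

\section{Archimedean local heights}\label{ss:4}

Fix $\bu\colon E\to\dC$ above a real place $\bv$. In this chapter $X=X_L^{\bu}$, and $\mathcal V$ is the polarized complex variation of Hodge structure realizing $\rM_{L,\lambda}$ \cite[\S3.6]{Liu}. In the standard variation, the negative line has type $(1,-1)$.

\subsection{The Green pairing}

Write the flat connection as $D=D'+D''$ according to total Hodge type, and put $DD^c=\frac{i}{2\pi}D'D''$. The K\"ahler identities hold for these operators \cite[\S2]{Zuc79}. So there is a pseudodifferential operator $\mathsf G$ such that $a=-DD^c\mathsf Ga$ for every exact $\mathcal V$-valued current $a$ of total type $(r,r)$. For two such currents with disjoint singular supports, put
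\[
[a_1,a_2]=\int_X(\mathsf Ga_1,a_2),
\]
using the flat hermitian form. For smooth forms, $[-DD^cb,a_2]=\int_X(b,a_2)$, and similarly in the second variable.

Let $\bZ_1,\bZ_2$ be disjoint cohomologically trivial special classes, with currents of integration $\delta_1,\delta_2$. Their local height is
\begin{equation}\label{eq:green}
\langle\bZ_1,\bZ_2\rangle^{\bu}=\tfrac12[\delta_1,\delta_2].
\end{equation}
For constant coefficients this is the usual formula with harmonic Green currents \cite[\S10]{LL21}. In general, the local height is that of the corresponding cycles on an abelian scheme over $X$ \cite[proof of Proposition~4.5]{Liu}. The $\mathcal V$-valued forms are fiberwise translation-invariant forms on this scheme, and $D',D''$ become $\partial,\bar\partial$. The current of each cycle differs from its invariant representative by $\partial\bar\partial$ of a current supported over its support in $X$. This does not affect the pairing, and \eqref{eq:green} follows.

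\subsection{Schwartz forms with coefficients}

Choose coordinates on $V(\bv)\otimes_{E,\bu}\dC$ in which the form is $\sum_{A=1}^nx_Ax^*_A$, with $x_a^*=\ol{x_a}$ for $a<n$ and $x_n^*=-\ol{x_n}$. On $k$-tuples we have coordinates $x_{Aj},x^*_{Aj}$, with derivations $\partial_{Aj},\partial^*_{Aj}$. We write Schwartz functions as $f(x)e^{-2\pi\tr T(x)}$ and let operators act on $f$. The operators
\[
z_{Aj}=x_{Aj}-\tfrac1{2\pi}\partial^*_{Aj},\qquad z^*_{Aj}=x^*_{Aj}-\tfrac1{2\pi}\partial_{Aj}
\]
commute with each other. The summands $\mathfrak p^+$ and $\mathfrak p^-$ of the complexified Lie algebra of $G_k(F_{\bv})$ have bases acting by
\[
\mathsf R_{ij}=\tfrac12\sum_Az_{Ai}z^*_{Aj},\qquad\sL_{ij}=\tfrac1{2\pi}\sum_A\partial_{Ai}\partial^*_{Aj}.
\]
These formulas hold in every signature. The operator $\mathsf H_j=\frac12\sum_A(z_{Aj}\partial_{Aj}+z^*_{Aj}\partial^*_{Aj})$ comes from the compact torus, up to an additive constant. It kills vectors of weight $\delta^r$, the weight of the Gaussian of a definite space. We have
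\[
\tfrac12\sum_A(x_{Aj}\partial_{Aj}+x^*_{Aj}\partial^*_{Aj})=\mathsf H_j+\sL_{jj}.
\]

This is an identity in the Lie algebra, and we use it as follows. Let $f$ be a $T$-th Whittaker function on $G_k(F_\infty)$. Let $f^\circ(a)$ be the quotient of $f(m(a))$ by the holomorphic Whittaker function of weight $\delta^r$. Let $a_t$ be obtained by multiplying a set $I$ of columns of $a_{\bv}$ by $\sqrt t$. If $\sum_{j\in I}\mathsf H_jf=cf$, then
\begin{equation}\label{eq:euler}
t\frac{\mathrm d}{\mathrm dt}\bigl(t^{-c}f^\circ(a_t)\bigr)=t^{-c}\sum_{j\in I}(\sL_{jj}f)^\circ(a_t).
\end{equation}

Put $f_0=\exp(-2\pi\sum_j|x_{nj}|^2)$, $w_j=-\partial_{nj}$ and $w_j^*=-\partial^*_{nj}$. The Fock model consists of the polynomials in $z_{aj},z^*_{aj}$ (for $a<n$), $w_j,w_j^*$ applied to $f_0$. On it, $z_{nj}=\partial/\partial w_j$ and $z^*_{nj}=\partial/\partial w_j^*$. The elementary matrix $E_{AB}\in\mathfrak{gl}_n$ acts by $\sum_j(z^*_{Aj}\partial^*_{Bj}-z_{Bj}\partial_{Aj})$. Let $\xi_a,\bar\xi_a$ be the forms on the ball dual to $E_{an},E_{na}$, and put
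\[
\alpha_j=\sum_{a<n}z^*_{aj}\xi_a,\qquad\beta_j=\sum_{a<n}z_{aj}\bar\xi_a.
\]

Take $k=r$. Let $\mu(x,x^*)$ be the factor of $\mu^\lambda$ at $\bv$, a homogeneous polynomial of degree $d$. It is killed by all $\sL_{ij}$, because these operators insert the identity tensor, which the harmonic projection kills. Define
\[
\varphi_\lambda=\mu(z,z^*)\prod_{j}(i\alpha_j\beta_j)f_0,\qquad
\nu_{\lambda,j}=\mu(z,z^*)\prod_{j'\neq j}(i\alpha_{j'}\beta_{j'})f_0.
\]
Then $\varphi_{\mathbf 0}$ is the Kudla--Millson form, of weight $\delta^r$. Since $z_{nj},z^*_{nj}$ kill $f_0$, the coefficients have Hodge type $(0,0)$.

\begin{lemma}\label{le:fock}
We have $D\varphi_\lambda=0$ and $\sL_{jj}\varphi_\lambda=-DD^c\nu_{\lambda,j}$.
\end{lemma}

\begin{proof}
Write $D'=\nabla'+\bar\theta$ and $D''=\nabla''+\theta$, where $\theta=\sum\xi_aE_{an}$ and $\bar\theta=\sum\bar\xi_aE_{na}$ act on the coefficients, and
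\[
\nabla'=-\sum_j\Bigl(\alpha_jw_j^*+\frac{\partial}{\partial w_j}\sum_{a<n}\xi_a\partial_{aj}\Bigr),\qquad
\nabla''=\sum_j\Bigl(\beta_jw_j+\frac{\partial}{\partial w^*_j}\sum_{a<n}\bar\xi_a\partial^*_{aj}\Bigr).
\]
Below, $\mu$ and its partial derivatives are evaluated at $(z_{aj},z^*_{aj})$, with the $n$-th coordinates set to zero. The equivariance of $\mu$ gives
\[
\theta\mu=-\sum_j\alpha_j\partial^*_{nj}\mu,\qquad\bar\theta\mu=\sum_j\beta_j\partial_{nj}\mu,\qquad
\bar\theta(\partial^*_{n1}\mu)=\sum_j\beta_j\partial_{nj}\partial^*_{n1}\mu-\sum_{a<n}\bar\xi_a\partial^*_{a1}\mu.
\]
Every term of $D\varphi_\lambda$ contains $\alpha_j^2$ or $\beta_j^2$, so $D\varphi_\lambda=0$.

For the second identity take $j=1$. Omit this index and the common factor $\prod_{j>1}(i\alpha_j\beta_j)f_0$. Then $D''\mu=\beta w\mu-\alpha\,\partial_n^*\mu$, and
\[
-D'D''\mu=ww^*\alpha\beta\mu+\sum_{a<n}\bigl(\xi_a\bar\xi_a\mu+\xi_a\beta\,\partial_a\mu+\alpha\bar\xi_a\,\partial_a^*\mu\bigr)-\alpha\beta\,\partial_n\partial_n^*\mu.
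\]
By harmonicity, the last term is $\alpha\beta\sum_{a<n}\partial_a\partial_a^*\mu$. So the right-hand side is
\[
\Bigl(ww^*+\sum_{a<n}\partial_a\partial_a^*\Bigr)(\alpha\beta\mu)=2\pi\sL_{11}(\alpha\beta\mu).
\]
Multiplying by $i/2\pi$ gives the lemma.
\end{proof}

\subsection{Comparison with the Eisenstein series}

The function $(\mu^\lambda(x_1),\mu^\lambda(x_2))$ of two $r$-tuples is a polynomial in $T(x_1,x_2)$, independent of the signature. Substituting the $\mathsf R_{ij}$ at all real places gives a differential operator $\cP_\lambda$ on $G_n(F_\infty)$. In any Weil representation it acts by $\mu^\lambda(z,z^*)$ on the first $r$ variables and by the conjugate operator on the others. By harmonicity, it takes the Gaussian $\Phi^0_\infty$ to the function $\Phi^\lambda_\infty$ of \cite[Definition~2.23]{Liu}. Put $\sL=\sum_{j=1}^n\sL_{jj}$.

\begin{lemma}\label{le:commute}
If $f$ is a vector of weight $\delta^r$ in any representation, then $\sL\cP_\lambda f=\cP_\lambda\sL f$.
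\end{lemma}

\begin{proof}
The commutator lies in $U(\mathfrak p^+)U(\mathfrak k)$. So it acts on such vectors as a polynomial $Q(\mathsf R)$ independent of the representation. Take $f=\Phi^0_\infty$. Both $\sL\Phi^0_\infty$ and $\sL\Phi^\lambda_\infty$ vanish, so $Q(\mathsf R)\Phi^0_\infty=0$. In the Fock model of a definite space of dimension $n$, the $\mathsf R_{ij}$ are algebraically independent polynomials. Hence $Q=0$.
\end{proof}

Let $\Phi^\infty=\phi_1\otimes\ol{\phi_2}$ be regularly supported at some finite place, with $\phi_1,\phi_2$ fixed by $L$. For nonsingular $T\in\Herm_n(F)$, let $\mathfrak e_T(g)$ be the $T$-th Fourier coefficient of $E'(0,g,\Phi^0_\infty\Phi^\infty)$. For a place $v$, put
\[
\mathfrak E^\lambda_{T_1,T_2,v}=\sum_{\substack{\partial T=(T_1,T_2)\\\Diff(T,V)=\{v\}}}\cP_\lambda\mathfrak e_T,
\]
where $\partial T$ is the pair of diagonal blocks, and $\Diff(T,V)$ is the set of places where $V$ does not represent $T$. For an equivariant family $\Psi$ of top forms indexed by $n$-tuples, put
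\[
I_T(\Psi)(g)=\vol^\natural(L)\int_X\sum_{x\in V(\bv)^n_T}\omega(g,h)\bigl(\Psi e^{-2\pi\tr T}\otimes\Phi^{0,\bv}_\infty\otimes\Phi^\infty\bigr)(x).
\]

We use the archimedean arithmetic Siegel--Weil formula in trivial weight \cite[Theorems~4.17 and~4.20]{Liu11}, normalized as in \cite[\S10]{LL21}. It says that if $\Diff(T,V)=\{\bv\}$, then on the Siegel parabolic $\mathfrak e_T$ is $I_T$ of the star product of the $n$ Green functions $\int_1^\infty f_0(\sqrt tx_j)\rd t/t$. By \cite{GS19}, this can be written as
\begin{equation}\label{eq:scalar}
\mathfrak e_T=I_T\Bigl(\int_1^\infty\sum_{j=1}^n\nu_j(\sqrt tx)\frac{\mathrm dt}t\Bigr),\qquad
\nu_j=\prod_{j'\neq j,\ j'\leq n}(i\alpha_{j'}\beta_{j'})f_0.
\end{equation}

Let $\vartheta^{\bu}(g,\phi_i)$ be the theta series of $V(\bv)$ formed with $\varphi_\lambda$ at $\bv$, with $\mu^\lambda$ times the Gaussian at the other real places, and with $\phi_i$. It is an automorphic function on $G(\bA_F)$ with values in closed $\mathcal V$-valued forms on $X$. Denote its Fourier coefficients by $\vartheta^{\bu}_{T}$.

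\begin{proposition}\label{pr:arch}
Suppose that all $Z^\lambda_T(\phi_i)_L$ are cohomologically trivial. For all $T_1,T_2\in\Herm_r(F)$ and $g_1,g_2\in G(F_\infty)$, the forms $\vartheta^{\bu}_{T_i}(g_i,\phi_i)$ are exact, and
\begin{multline*}
\mathfrak E^\lambda_{T_1,T_2,\bv}(g_1,g_2)+\vol^\natural(L)\bigl[\vartheta^{\bu}_{T_1}(g_1,\phi_1),\vartheta^{\bu}_{T_2}(g_2,\phi_2)\bigr]\\
=2\vol^\natural(L)\langle\bZ^\lambda_{T_1}(\phi_1)_L(g_1),\bZ^\lambda_{T_2}(\phi_2)_L(g_2)\rangle^{\bu}.
\end{multline*}
Here $\bZ^\lambda_{T}$ is zero unless $T$ is totally positive definite.
\end{proposition}

\begin{proof}
All terms transform alike under the unipotent radicals and the maximal compact subgroups. So assume $g_i=m(a_i)$.

\emph{The geometric side.} Let $\varphi_i(t)$ be obtained from $\vartheta^{\bu}_{T_i}(g_i,\phi_i)$ by replacing $\varphi_\lambda(x)$ with $t^{-d/2}\varphi_\lambda(\sqrt tx)$. Define $\psi_i(t)$ in the same way from $\sum_j\nu_{\lambda,j}$. By \eqref{eq:euler} and Lemma \ref{le:fock},
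\[
t\frac{\mathrm d}{\mathrm dt}\varphi_i(t)=-DD^c\psi_i(t).
\]
The form $\varphi_\lambda$ is $f_0$ times a polynomial of degree $d+2r$ in the positive coordinates. Its top term is $\mu$ times the top term of $\varphi_{\mathbf 0}$. For an independent tuple $x$, the forms $\varphi_{\mathbf 0}(\sqrt tx)$ tend to integration over the special cycle of $x$, and $t^rf_0(\sqrt tx)$ has locally bounded mass. So as $t\to\infty$, $\varphi_i(t)$ tends to the current $\delta_i$ of $\bZ^\lambda_{T_i}(\phi_i)_L(g_i)$, and the convergence is smooth away from the special cycles.

It follows that $\varphi_i(t)$ is exact. Since $\mathsf G$ is pseudolocal and the cycles are disjoint, $[\varphi_1(t),\varphi_2(t)]$ tends to $[\delta_1,\delta_2]$. Therefore
\begin{equation}\label{eq:flow}
[\delta_1,\delta_2]-[\varphi_1(1),\varphi_2(1)]
=\int_1^\infty\!\!\int_X\Bigl((\psi_1(t),\varphi_2(t))+(\varphi_1(t),\psi_2(t))\Bigr)\frac{\mathrm dt}t.
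\end{equation}

\emph{The analytic side.} Let $\Diff(T,V)=\{\bv\}$. Differentiate the star product formula with respect to the scaling of $x_1$. By \eqref{eq:euler}, we get $\sL_{11}\mathfrak e_T=-I_T(\nu_1)$ on the Siegel parabolic.

The complexified maximal compact subgroup $\GL_n\times\GL_n$ acts linearly on the $\alpha_j$ and on the $\beta_j$. So the forms obtained by deleting one $\alpha$ and one $\beta$ span a quotient of $\mathfrak p^-\otimes\delta^r$, in which $\sL_{jj}$ corresponds to $\nu_j$. The translates of $\sL_{11}$ under the subgroup $\mathrm U(n)$ of the Siegel parabolic span $\mathfrak p^-$. Hence the identity holds on the parabolic for all of $\mathfrak p^-$. By the Iwasawa decomposition, it holds on the whole group. Lemma \ref{le:commute} now gives
\begin{equation}\label{eq:lower}
\sL\cP_\lambda\mathfrak e_T=-\sum_{j=1}^n\cP_\lambda I_T(\nu_j).
\end{equation}
At $\bv$, the operator $\cP_\lambda$ takes $\nu_j$ to $(\nu_{\lambda,j},\varphi_\lambda)$ for $j\leq r$, and to $(\varphi_\lambda,\nu_{\lambda,j-r})$ for $j>r$.

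Fix $(T_1,T_2)$. Every tuple $x$ that occurs is a basis, and its majorant is a constant plus a positive multiple of $\sum_j|(xa)_{nj}|^2$, where $a=\mathrm{diag}(a_1,a_2)$. As $X$ is compact, this sum is bounded below by a positive constant. So the sums over $T$ and the integrals over $t$ converge absolutely, with exponential decay in $t$. By \eqref{eq:scalar}, $\mathfrak e_T^\circ$ and all its derivatives decay exponentially along the ray $a_t$ scaling all columns. The same then holds for $(\cP_\lambda\mathfrak e_T)^\circ$.

Integrate \eqref{eq:lower} along this ray, using \eqref{eq:euler} with $c=d$, and sum over $T$. We find that $\mathfrak E^\lambda_{T_1,T_2,\bv}(g_1,g_2)$ is $\vol^\natural(L)$ times the right-hand side of \eqref{eq:flow}. The proposition follows from \eqref{eq:green}.
\end{proof}

\section{Proof of main results}\label{ss:5}

\subsection{The motivic doubling kernel}

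\begin{theorem}\label{th:kernel}
Let $\phi'_1,\phi'_2$ be decomposable $L$-invariant functions that form an admissible pair at each $v\mid\Diamond$, and that equal the characteristic function of $(\Lambda^\Diamond)^r$ away from $\Diamond$. There is $\ttt\in\dT$ with $\chi(\ttt)=1$ such that, for $\phi_i=\ttt\phi'_i$, all $Z^\lambda_T(\phi_i)_L(g)$ lie in the domain of the height pairing and parts (2) and (3) of Theorem \ref{th:main} hold.
\end{theorem}

By \eqref{eq:zeta}, $\ttt$ does not change the zeta integral. So Theorem \ref{th:main} follows from this theorem and Proposition \ref{pr:test}.

\begin{proof}
Let $\ttt$ be the normalized product of the operator $\ttt_0$ of Lemma \ref{le:trivial} and the operators $\ttt_u$ of Theorem \ref{th:bad} for $u\mid\Diamond$. Include also the operator $\ttt_0$ for a second prime $\ell'\notin\Diamond$ that is inert in $E_0$. Then all classes lie in the domain of the pairing. With $\Phi^\infty=\phi_1\otimes\ol{\phi_2}$, define
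\[
\mathfrak I(g_1,g_2)=\bigl(\cP_\lambda E'(0,\cdot,\Phi^0_\infty\Phi^\infty)\bigr)(g_1,g_2)
+\frac{\vol^\natural(L)}2\sum_{\bu\colon E\to\dC}\bigl[\vartheta^{\bu}(g_1,\phi_1),\vartheta^{\bu}(g_2,\phi_2)\bigr].
\]
This is a smooth function of moderate growth on $(G(F)\backslash G(\bA_F))^2$.

Let $g_1,g_2\in G(\bA_F^\Diamond)$. The function $\Phi^\infty$ is regularly supported at two places. So the singular Fourier coefficients of the Eisenstein derivative vanish \cite[Proposition~2.20(2)]{Liu}, and the first term of $\mathfrak I$ has $(T_1,T_2)$-th coefficient $\sum_v\mathfrak E^\lambda_{T_1,T_2,v}$. For finite $v$, this is the term $\mathfrak E_{T_1,T_2}(\cdot,\Phi^\lambda_\infty\Phi^\infty)_v$ of \cite[Definition~2.22]{Liu}, because the archimedean Whittaker functions enter only through their values at $s=0$. It vanishes unless $T_1,T_2$ are totally positive definite.

By regular support, the special classes also vanish for singular $T_i$, and the two cycles are disjoint. Their height is the sum of local heights \cite[Proposition~4.5]{Liu}. At places above $\ell$, the local term in Beilinson's pairing is an intersection number on the smooth model, and we compute it with $\ell'$. We compare $\vol^\natural(L)$ times the local heights with the Fourier coefficient of $\mathfrak I$.
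\begin{enumerate}
\item Suppose that $v\nmid\Diamond$ is inert. By \cite[Proposition~5.2(1) and Remark~5.3]{Liu}, which rest on \cite{LZ22}, the local height multiplied by $\vol^\natural(L)\log\|u\|$ equals $\mathfrak E^\lambda_{T_1,T_2,v}$. The hypotheses hold by Lemma \ref{le:trivial}, as $\ttt$ is supported at primes split in $E_0$.
\item Suppose that $v\nmid\Diamond$ splits. The closures of the cycles in the smooth model are disjoint \cite[Lemma~7.2]{LL21}. So the local heights vanish, as does $\mathfrak E^\lambda_{T_1,T_2,v}$.
\item Suppose that $v\mid\Diamond$. The local heights vanish by Theorem \ref{th:bad}. The term $\mathfrak E^\lambda_{T_1,T_2,v}$ is an empty sum if $v$ splits. If $v$ is nonsplit, then $W_T(s,1,\Phi_v)$ vanishes identically unless $T\in T(\supp\Phi_v)+\Herm_n(O_{F_v})^\vee$. This is seen by integrating first over $\Herm_n(O_{F_v})$, as in \cite[Lemma~2.21]{Liu}. By admissibility such $T$ are represented by $V_v$. Thus $\mathfrak E^\lambda_{T_1,T_2,v}=0$.
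\item At the real places, Proposition \ref{pr:arch} identifies the local heights with the remaining terms.
\end{enumerate}

So the series in Theorem \ref{th:main}(2) is the Fourier series of the smooth function $\mathfrak I$, and converges absolutely. Its terms are holomorphic in $g_1$ and antiholomorphic in $g_2$. Since $G(F)G(\bA_F^\Diamond)$ is dense in $G(\bA_F)$, part (2) follows.

For (3), the theta series $\vartheta^{\bu}$ are orthogonal to $\pi$ by Lemma \ref{le:theta}(1). The first term of $\mathfrak I$ is the derivative of the Eisenstein series of the holomorphic section $\cP_\lambda f^{(s)}_{\Phi^0_\infty\Phi^\infty}$. At $s=0$, this section is the Siegel--Weil section of $\Phi^\lambda_\infty\Phi^\infty$. As $L(\frac12,\pi)=0$, the derivative of the doubling integral depends only on the value of the section at $s=0$. For the Siegel--Weil section, this derivative is the right-hand side of (3), by \cite[Proposition~2.29]{Liu}.
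\end{proof}

\subsection{Central derivatives of $L$-functions}

\begin{proof}[Proof of Corollary \ref{co:bb}]
Let $\mathbf M$ be the finite-dimensional space of holomorphic forms of weight $\lambda$ and of a sufficiently small level, hyperspecial outside $\Diamond$. Then $\mathfrak I\in\mathbf M\otimes\ol{\mathbf M}$. Fourier coefficients at points of $G(\bA_F^\Diamond)$ separate $\mathbf M$. So the Petersson product with $\varphi_i$ is, on $\mathbf M$, a finite linear combination of components of such coefficients. Let $c_i$ be the same combination of the $Z^\lambda_T(\phi_i)_L(g)$. Theorem \ref{th:main} gives the first assertion.

A spherical operator $\mathtt s$ of $H$ away from $\Diamond$ acts on $\phi_1$ as the corresponding spherical operator of $G$ \cite[Proposition~A.5]{Liu11}. The latter preserves $\mathbf M$. Hence
\[
\langle\mathtt s^*c_1,c_2\rangle^\ell_{\lambda,L}=\chi(\mathtt s)\langle c_1,c_2\rangle^\ell_{\lambda,L}.
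\]
If $L'(\frac12,\pi)\neq0$, choose $\underline\varphi$ with nonzero zeta integral. Then no $\mathtt s$ with $\chi(\mathtt s)\neq0$ annihilates $c_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:aipf}]
Under the modularity hypothesis, $\Theta^\lambda_\phi(\varphi)$ depends only on the image $\Theta(\phi,\varphi)\in\sigma^\infty$. So both sides of \eqref{eq:conj} are $H(\bA_F^{\infty,\ell})$-invariant sesquilinear forms on the irreducible admissible representation $(\sigma^\infty)^{L_\ell}$. The left-hand side is therefore a constant in $\dC\otimes\dQ_\ell$ times $\fZ$. For the pair of Theorem \ref{th:main}, it equals the integral in part (3). By part (1), this determines the constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:gl}]
The representation $\Pi$ is tempered \cite{Car12}, and its archimedean components show that it is conjugate symplectic. Since it is cuspidal, every member of its global packet for $G$ occurs in the discrete spectrum \cite{Mok15}. Take the holomorphic discrete series at the real places, and a generic member of the local packet at each finite place, spherical almost everywhere. The resulting $\pi$ is tempered, hence cuspidal. It has root number $-1$, and the $X_L$ are proper because $F\neq\dQ$.
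\end{proof}

\begin{thebibliography}{DvHKZ}
\bibitem[BZ76]{BZ76} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $\GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).
\bibitem[Car12]{Car12} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[CS17]{CS17} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[Chi]{Chi} Z. Chi, \emph{Spherical representations of unitary groups at ramified places and the arithmetic inner product formula}, arXiv:2602.02492.
\bibitem[DvHKZ]{DvHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.
\bibitem[Dat09]{Dat09} J.-F. Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).
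\bibitem[Du]{Du} T. Du, \emph{Modularity of Heegner cycles and arithmetic inner products on Kuga--Sato varieties}, arXiv:2611.31153.
\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[FM06]{FM06} J. Funke and J. Millson, \emph{Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms}, Amer. J. Math. 128 (2006).
\bibitem[GS19]{GS19} L. Garcia and S. Sankaran, \emph{Green forms and the arithmetic Siegel--Weil formula}, Invent. Math. 215 (2019).
\bibitem[GZ86]{GZ86} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).
\bibitem[Hub96]{Hub96} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.
\bibitem[KM90]{KM90} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
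\bibitem[LL21]{LL21} C. Li and Y. Liu, \emph{Chow groups and $L$-derivatives of automorphic motives for unitary groups}, Ann. of Math. 194 (2021).
\bibitem[LL22]{LL22} C. Li and Y. Liu, \emph{Chow groups and $L$-derivatives of automorphic motives for unitary groups, II}, Forum Math. Pi 10 (2022).
\bibitem[LZ22]{LZ22} C. Li and W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Liu11]{Liu11} Y. Liu, \emph{Arithmetic theta lifting and $L$-derivatives for unitary groups, I}, Algebra Number Theory 5 (2011).
\bibitem[Liu26]{Liu26} Y. Liu, \emph{Archimedean arithmetic Siegel--Weil formula for general weights over Shimura curves}, arXiv:2605.01646.
\bibitem[Liu]{Liu} Y. Liu, \emph{Motivic generating functions and $L$-derivatives of cohomological automorphic representations}, arXiv:2611.10478.
\bibitem[MP19]{MP19} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
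\bibitem[Mok15]{Mok15} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Symmetric power functoriality for Hilbert modular forms}, arXiv:2212.03595.
\bibitem[PR24]{PR24} G. Pappas and M. Rapoport, \emph{$p$-adic shtukas and Shimura varieties}, Camb. J. Math. 12 (2024).
\bibitem[Qiu]{Qiu} C. Qiu, \emph{Periods and central $L$-derivatives for unitary groups}, arXiv:2612.41199.
\bibitem[RZ96]{RZ96} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
\bibitem[Rau]{Rau} M. Raum, \emph{The geometric unitary Kudla conjecture}, arXiv:2603.04282.
\bibitem[Sch]{Sch} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[SW13]{SW13} P. Scholze and J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
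\bibitem[Yam14]{Yam14} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).
\bibitem[YZZ13]{YZZ13} X. Yuan, S. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies 184, 2013.
\bibitem[Zha]{Zha} M. Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.
\bibitem[Zha97]{Zha97} S. Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. 130 (1997).
\bibitem[Zuc79]{Zuc79} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).
\end{thebibliography}

\end{document}
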